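\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\ovl}{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ks}{k^{\mathrm{s}}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

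\begin{document}

\title{Optimal destabilisation of rational orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field and let $G$ be a reductive or pseudo-reductive $k$-group acting on an affine $k$-scheme $X$. We show that a point $x\in X(k)$ whose $G(k)$-orbit is not cocharacter-closed has a canonical class of optimal destabilising cocharacters. If $k$ is perfect this is Kempf's theorem. Over an imperfect field it applies even when the geometric orbit of $x$ is closed. The proof replaces $G$ with its Weil restrictions to subfields, whose geometric orbits are fine enough to tell rational orbits apart. We deduce that cocharacter-closedness is unaffected by separable field extensions, and we show that accessibility partially orders the rational orbits. Finally, we prove the strong form of Tits's Centre Conjecture for the destabilising locus of $x$, over any field and without case distinctions.
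\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Many rationality results in invariant theory rest on a theorem of Kempf \cite{Ke} and Rousseau \cite{Ro}: if an orbit of a reductive group on an affine variety is not closed, then there is a best way to destabilise it. In this paper we prove the corresponding theorem for orbits of the group of rational points over an arbitrary field.

Let $k$ be a field, with separable closure $\ks$ and algebraic closure $\ovl{k}$. Let $G$ be a smooth affine $k$-group acting on an affine $k$-scheme $X$ of finite type. We write $Y_k(G)$ for the set of $k$-homomorphisms $\Gm\to G$. For $x\in X(k)$ and $\lambda\in Y_k(G)$ we put $x_\lambda:=\lim_{a\to0}\lambda(a)\cdot x$ whenever this limit exists. The cocharacter $\lambda$ determines subgroups $U_\lambda\subseteq P_\lambda$ of $G$; if $G$ is reductive, they are a parabolic subgroup $P_\lambda$ and its unipotent radical. The following substitute for orbit closures comes from \cite{BMRT} and \cite{BHMR}.

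\begin{defn}\label{defn:accessible}
Let $x,y\in X(k)$. We say that $y$ is \emph{$1$-accessible} from $x$ over $k$ if $y\in G(k)\cdot x_\lambda$ for some $\lambda\in Y_k(G)$. We say that $y$ is \emph{accessible} from $x$ if it can be reached from $x$ in finitely many such steps. The point $x$, or its orbit $G(k)\cdot x$, is \emph{cocharacter-closed} over $k$ if every point accessible from $x$ lies in $G(k)\cdot x$.
\end{defn}

For reductive $G$, Bate, Herpel, Martin and R\"ohrle proved that exactly one cocharacter-closed orbit is accessible from $x$, and that it is $1$-accessible \cite[Thm.\ 1.3]{BHMR}. This is a rational Hilbert--Mumford Theorem. It does not single out a cocharacter. The optimality theorems of Hesselink \cite{He} and of Bate, Martin, R\"ohrle and Tange \cite{BMRT} do single one out, over any field, but they need a Zariski closed $G$-stable set that contains a limit of $x$ and does not contain $x$. Over an imperfect field there may be no such set, because $x$ and $x_\lambda$ can lie in one closed geometric orbit without being $G(\ks)$-conjugate (Example~\ref{ex:frobenius}). Our main result covers this case too. It depends on the choice of a norm on cocharacters, as Kempf's does (see Section~\ref{sec:building}).

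\begin{thm}\label{thm:optimal}
Suppose $G^\circ$ is pseudo-reductive, and fix a norm. To each $x\in X(k)$ that is not cocharacter-closed over $k$ one can attach a non-empty set $\Omega_k(x)\subseteq Y_k(G)$ with the following properties.
\begin{itemize}
\item[(i)] If $\lambda\in\Omega_k(x)$ then $x_\lambda$ exists, and $G(k)\cdot x_\lambda$ is the unique cocharacter-closed orbit accessible from $x$.
\item[(ii)] The group $P(x):=P_\lambda$ is the same for all $\lambda\in\Omega_k(x)$, and $U_\lambda(k)$ acts simply transitively on $\Omega_k(x)$.
\item[(iii)] We have $\Omega_k(g\cdot x)=g\,\Omega_k(x)\,g^{-1}$ for $g\in G(k)$, and $G_x(\ks)\subseteq P(x)(\ks)$.
\item[(iv)] If $\ell/k$ is separable algebraic then $x$ is not cocharacter-closed over $\ell$, and $\Omega_k(x)=\Omega_\ell(x)\cap Y_k(G)$.
\end{itemize}
\end{thm}

The set $\Omega_k(x)$ consists of the indivisible cocharacters that maximise an explicit order of contact divided by the norm. For perfect $k$ it is Kempf's optimal class.

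Our first application concerns Galois ascent: does a cocharacter-closed point stay cocharacter-closed over a separable extension? For connected reductive $G$ this is proved in \cite[Thm.\ 1.5]{BHMR} under the hypothesis that the reduced geometric stabiliser of $x$ is defined over $k$. It also follows from Tits's Centre Conjecture when the cocharacters that destabilise $x$ form a subcomplex of the building; compare \cite{BMR1}. To our knowledge the general case has remained open.

\begin{thm}\label{thm:separable}
Suppose $G^\circ$ is pseudo-reductive. Let $x\in X(k)$ and let $\ell/k$ be any separable field extension. Then $x$ is cocharacter-closed over $k$ if and only if it is cocharacter-closed over $\ell$.
\end{thm}

\noindent Neither separability nor pseudo-reductivity can be dropped (Examples~\ref{ex:frobenius} and \ref{ex:affine}).

The next result needs no hypothesis on $G$. Part (i) is known for reductive groups over perfect fields \cite[Thm.\ 3.3]{BMRT}. Part (ii) answers a question from \cite{BHMR}, where antisymmetry is obtained under additional hypotheses.

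\begin{thm}\label{thm:order}
Let $G$ be any smooth affine $k$-group.
\begin{itemize}
\item[(i)] Let $x\in X(k)$ and $\lambda\in Y_k(G)$. If $x_\lambda$ exists and is $G(\ks)$-conjugate to $x$, then it is $U_\lambda(k)$-conjugate to $x$.
\item[(ii)] Accessibility is a partial order on the set of $G(k)$-orbits in $X(k)$.
\end{itemize}
\end{thm}

We end with the Centre Conjecture itself. Call a closed convex subset $\Sigma$ of a spherical building \emph{completely reducible} if each of its points has an opposite in $\Sigma$. The strong form of the conjecture says that if $\Sigma$ is not completely reducible, then some point of $\Sigma$ is fixed by all automorphisms of the building that stabilise $\Sigma$; see \cite{Se}, \cite{BMR2}. Kleiner and Leeb asked whether such a $\Sigma$ even lies in a ball of radius $\pi/2$ \cite{KL}. The conjecture is known for subcomplexes of thick buildings, by the case-by-case work of M\"uhlherr--Tits \cite{MT}, Leeb--Ramos-Cuevas \cite{LR} and Ramos-Cuevas \cite{Ra}. It is also known when $\dim\Sigma\leq2$ \cite{BL}.

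The convex sets that arise in invariant theory are the \emph{destabilising loci} $\Sigma_x$, made up of the directions in which $x$ has a limit \cite{BMR3}. They can have any dimension, and they need not be subcomplexes.

\begin{thm}\label{thm:centre}
Let $G$ be a pseudo-reductive $k$-group and let $x\in X(k)$.
\begin{itemize}
\item[(i)] $\Sigma_x$ is completely reducible if and only if $x$ is cocharacter-closed over $k$.
\item[(ii)] If $\Sigma_x$ is not completely reducible, then it has a point that is fixed by every automorphism of the building stabilising $\Sigma_x$, and that is at distance at most $\pi/2$ from every point of $\Sigma_x$.
\end{itemize}
\end{thm}

\noindent This includes the fixed point subcomplexes of subgroups of $G$ (Corollary~\ref{cor:cr}). We do not prove the conjecture for arbitrary convex sets.

Our method comes from the work of Bate, Martin, R\"ohrle and Sercombe on subgroups of pseudo-reductive groups \cite{BMRS}. They use the adjunction between Weil restriction and extension of scalars to lift, or \emph{levitate}, subgroups of a reductive group to a pseudo-reductive group above it. They show that in a Weil restriction tori and parabolic subgroups always levitate, while a non-smooth subgroup may not \cite[Thms.\ 1.3, 1.4 and \S4.5]{BMRS}. We put both facts to use. Over a separably closed field, cocharacters levitate to every Weil restriction of $G$, so limits survive. A transporter with no rational point, however, disappears in a suitable Weil restriction. Hence a proper degeneration of rational orbits becomes a proper degeneration of geometric orbits. This supplies the equations that were missing from Kempf's argument.

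Section~\ref{sec:prelim} collects background. In Section~\ref{sec:separating} we separate rational orbits and prove Theorem~\ref{thm:order}. Theorems~\ref{thm:optimal} and \ref{thm:separable} are proved in Section~\ref{sec:optimal}, and Theorem~\ref{thm:centre} in Section~\ref{sec:centres}.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $G$ is a smooth affine $k$-group, possibly disconnected. Subgroups and stabilisers are taken in the sense of schemes. An affine $k$-group $H$ of finite type has a largest smooth subgroup $H^{\sm}$, and $H^{\sm}(\ks)=H(\ks)$ \cite[C.4.1]{CGP}. A smooth connected affine $k$-group is \emph{pseudo-reductive} if it has no non-trivial smooth connected unipotent normal subgroup. This property is preserved by separable field extensions \cite[1.1.9]{CGP}.

\subsection{Cocharacters and limits}\label{sec:limits}

Let $\lambda\in Y_k(G)$. The subgroups $P_\lambda$, $L_\lambda$ and $U_\lambda$ consist of the points $g$ for which $\lim_{a\to0}\lambda(a)g\lambda(a)^{-1}$ exists, equals $g$ and equals $1$, respectively. They are smooth, and $P_\lambda=U_\lambda\rtimes L_\lambda$. The group $U_\lambda$ is connected, unipotent and split, and $P_\lambda U_{-\lambda}$ is open in $G$ \cite[2.1.8, 2.1.10]{CGP}.

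The scheme $X$ has a closed equivariant embedding in a finite-dimensional $G$-module $V$. Orbits and limits can be computed there, so from now on we take $X=V$. For a split torus $T$ of $G$ we write $Y(T)$ for its cocharacter lattice, and $\supp_T(x)$ for the set of weights in which $x\in V(k)$ has a non-zero component.

Let $V_{\lambda\geq r}$ be the sum of the weight spaces of $\lambda$ of weight at least $r$, and define $V_{\lambda>r}$, $V_{\lambda<r}$ and $V_{\lambda=r}$ likewise. The group $P_\lambda$ preserves $V_{\lambda\geq r}$, and $U_\lambda$ acts trivially on $V_{\lambda\geq r}/V_{\lambda>r}$. The limit $x_\lambda$ exists if and only if $x\in V_{\lambda\geq0}$, and then it is the component of $x$ of weight $0$. In that case
\begin{equation}\label{eq:ulimit}
(u\cdot x)_\lambda=x_\lambda\quad\text{and}\quad x_{u\lambda u^{-1}}=u\cdot x_\lambda\qquad\text{for all }u\in U_\lambda(k).
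\end{equation}
For $\lambda,\mu\in Y(T)$, inspection of $\supp_T(x)$ gives
\begin{align}
(x_\lambda)_\mu&=(x_\mu)_\lambda&&\text{if $x_\lambda$ and $x_\mu$ exist,}\label{eq:commute}\\
(x_\lambda)_\mu&=x_{n\lambda+\mu}\ \text{ for }n\gg0&&\text{if $x_\lambda$ and $(x_\lambda)_\mu$ exist.}\label{eq:compose}
\end{align}

\subsection{The vector building}\label{sec:building}

Suppose in this subsection that $G^\circ$ is pseudo-reductive. A \emph{norm} is a function $\|\cdot\|$ on $Y_{\ks}(G)$ that is invariant under $G(\ks)$ and $\Gal(\ks/k)$, and whose square is a positive definite integral quadratic form on the cocharacter lattice of each torus. For instance, take for $\|\lambda\|^2$ the sum of the squares of the weights of $\lambda$ in a faithful $G$-module. We fix a norm.

The maximal split tori of a smooth connected affine $k$-group are conjugate under its $k$-points \cite[C.2.3]{CGP}. Let $T$ be a maximal split torus of $G$ and let $\zeta\in Y(T)\otimes\R$. Put $P_\zeta:=P_\lambda\cap G^\circ$, where $\lambda\in Y(T)$ is any cocharacter having the same sign as $\zeta$ on every root of $T$. The \emph{vector building} $\V_k$ is the set of pairs $(T,\zeta)$, where $(T,\zeta)$ is identified with $(gTg^{-1},g\cdot\zeta)$ for $g\in P_\zeta(k)$. The image $\A_T$ of $Y(T)\otimes\R$ is an \emph{apartment}. We use the following standard facts.
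\begin{itemize}
\item[(V1)] Each map $Y(T)\otimes\R\to\V_k$ is injective, and any two points of $\V_k$ lie in a common apartment.
\item[(V2)] The Euclidean metrics on the apartments glue to a complete $\mathrm{CAT}(0)$ metric on $\V_k$. Thus geodesics are segments in apartments, and every non-empty closed convex set has a unique point nearest to the origin.
\item[(V3)] The filtration $(V_{\zeta\geq r})_{r\in\R}$ of $V$ defined by $\zeta\in Y(T)\otimes\R$ depends only on the image of $\zeta$ in $\V_k$.
\item[(V4)] Each $\lambda\in Y_k(G)$ defines a point $[\lambda]\in\V_k$, and $[\lambda]=[\mu]$ if and only if $\mu$ is $U_\lambda(k)$-conjugate to $\lambda$. The stabiliser of $[\lambda]$ in $G(k)$ is $P_\lambda(k)$. If $T$ is a maximal split torus of $P_\lambda$, then exactly one element of $Y(T)$ has class $[\lambda]$.
\end{itemize}
See \cite{BMR3} for the construction and \cite[\S C.2]{CGP} for the structure theory behind it. For (V2), note that $\V_k$ is the product of a Euclidean space with the cone over the Tits building of $G^\circ$, and apply \cite[II.10A.4, II.3.14, II.2.4]{BH}.

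The \emph{spherical building} is the unit sphere of $\V_k$ with the angular metric. By an \emph{automorphism} we mean an isometry of $\V_k$ that fixes the origin and permutes the apartments. For semisimple $G$ this includes all simplicial automorphisms of the Tits building. Given $x\in V(k)$, put
$$D_x:=\{\zeta\in\V_k\mid x\in V_{\zeta\geq0}\}.$$
The \emph{destabilising locus} $\Sigma_x$ is the intersection of $D_x$ with the unit sphere. Observe that $D_x\cap\A_T$ is the polyhedral cone on which all elements of $\supp_T(x)$ are non-negative.

\subsection{Weil restriction and levitation}\label{sec:weil}

Let $F$ be a subfield of $k$ such that $k/F$ is finite and purely inseparable. The Weil restriction $R_{k/F}(Z)$ of an affine $k$-scheme $Z$ of finite type is the affine $F$-scheme of finite type with points $A\mapsto Z(k\otimes_FA)$. The group $G^\natural:=R_{k/F}(G)$ is smooth \cite[\S A.5]{CGP}, and $G^\natural(F)=G(k)$. It acts linearly on $V^\natural:=R_{k/F}(V)$, which is $V$ regarded as a vector space over $F$.

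By adjunction, each $\lambda\in Y_k(G)$ corresponds to a cocharacter $\lambda^\natural\in Y_F(G^\natural)$. Explicitly, $\lambda^\natural(a)=\lambda(1\otimes a)$ for a unit $a$ of an $F$-algebra. It follows from the definitions that $\lambda^\natural$ and $\lambda$ induce the same grading of $V$, and that
\begin{equation}\label{eq:levitate}
P_{\lambda^\natural}=R_{k/F}(P_\lambda),\qquad U_{\lambda^\natural}=R_{k/F}(U_\lambda).
\end{equation}
In particular $x_{\lambda^\natural}=x_\lambda$ for $x\in V^\natural(F)=V(k)$, whenever either limit exists. If $G$ is connected reductive then $G^\natural$ is pseudo-reductive, and in the language of \cite{BMRS} the image of $\lambda^\natural$ and the group $P_{\lambda^\natural}$ are levitations of the image of $\lambda$ and of $P_\lambda$.

\section{Separating rational orbits}
\label{sec:separating}

In this section $G$ is an arbitrary smooth affine $k$-group. We begin by showing that Weil restriction detects the absence of rational points. The statement is in the spirit of Greenberg's approximation theorem \cite{Gr} and of the theory of prolongations \cite{MS}. We give a direct proof that allows $[k:k^p]$ to be infinite.

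\begin{prop}\label{prop:empty}
Suppose $k=\ks$. Let $Z$ be an affine $k$-scheme of finite type with $Z(k)=\emptyset$. Then there is a subfield $F$ of $k$ such that $k/F$ is finite and purely inseparable and $R_{k/F}(Z)$ is the empty scheme.
\end{prop}

\begin{proof}
If $k$ is perfect then $Z$ is empty and we take $F=k$. So let $k$ be imperfect of characteristic $p$, and let $B$ be a $p$-basis of $k$. For a finite subset $C$ of $B$ and a power $q$ of $p$, put $F(C,q):=k^q(B\setminus C)$. The monomials in $B$ with exponents less than $q$ form a basis of $k$ over $k^q$. Hence $k/F(C,q)$ is finite and purely inseparable, and for any field $E\supseteq k$ we have
$$k\otimes_{F(C,q)}E=E[t_b: b\in C]/(t_b^q: b\in C),\qquad\text{where }t_b=b\otimes1-1\otimes b.$$
These rings form an inverse system as $C$ and $q$ grow. Its limit is the ring $A$ of all formal power series over $E$ in the variables $t_b$ for $b\in B$. The left-hand tensor factors give a homomorphism $j\colon k\to A$ with $j(b)=b+t_b$. We regard $A$ as a $k$-algebra via $j$.

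Assume that all the schemes $R_{k/F(C,q)}(Z)$ are non-empty. After base change to $k$ they form a filtered inverse system of affine schemes. A filtered colimit of non-zero rings is non-zero, so the limit has a point over some field $E\supseteq k$. This point is a compatible family of elements of the sets $Z(k\otimes_{F(C,q)}E)$. It therefore gives a $k$-algebra homomorphism $k[Z]\to A$. Let $R\neq0$ be its image.

We claim that $R\otimes_kk^{1/p}$ is reduced. Write an element as a finite sum $z=\sum_Mc_M\otimes M^{1/p}$, where $M$ runs over the monomials in $B$ with exponents less than $p$. If $z^p=0$ then $\sum_Mc_M^p\,j(M)=0$ in $A$. Each $c_M^p$ lies in the subring $A'$ of power series in the $t_b^p$. The monomials in the $t_b$ with exponents less than $p$ are linearly independent over $A'$, and the $j(M)$ arise from them by a unitriangular change with coefficients in $E$. So each $c_M^p$ is zero. The $p$th power map on $A$ is injective, so $z=0$. This proves the claim.

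By the claim, $\Spec R$ is a non-empty geometrically reduced closed subscheme of $Z$. Such a scheme has a dense smooth open subscheme, and hence a point over $k=\ks$ \cite[030V, 056V, 056U]{Stacks}. This is a contradiction.
\end{proof}

The next lemma is proved by the open cell argument of \cite[Thm.\ 3.3]{BMRT}. We need it for non-reductive groups, so we repeat the argument.

\begin{lem}\label{lem:geometric}
Suppose $k=\ovl{k}$. If $y:=x_\lambda$ exists and lies in $G(k)\cdot x$, then $x\in U_\lambda(k)\cdot y$.
\end{lem}

\begin{proof}
The orbit map of $y$ is open, so $P_\lambda U_{-\lambda}\cdot y$ is an open neighbourhood of $y$ in the orbit $G\cdot y$. The curve $a\mapsto\lambda(a)\cdot x$, extended to $a=0$, lies in this orbit and passes through $y$. So it meets the neighbourhood at some $a\neq0$. Hence $x=gv\cdot y$ with $g\in P_\lambda(k)$ and $v\in U_{-\lambda}(k)$.

Now $v\cdot y=g^{-1}\cdot x$ lies in $V_{\lambda\geq0}$, and it also lies in $y+V_{\lambda<0}$. Thus $v\cdot y=y$. Write $g=ul$ with $u\in U_\lambda(k)$ and $l\in L_\lambda(k)$. Then $x=ul\cdot y$, so $y=x_\lambda=l\cdot y$ by \eqref{eq:ulimit}. Therefore $x=u\cdot y$.
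\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}(i)]
Put $y:=x_\lambda$, and let $Z$ be the closed subscheme of $U_\lambda$ defined by $u\cdot y=x$. We must show that $Z(k)\neq\emptyset$.

Suppose first that $k=\ks$, and let $F$ be as in Section~\ref{sec:weil}. The points $x$ and $y=x_{\lambda^\natural}$ are conjugate under $G^\natural(F)$. By Lemma~\ref{lem:geometric}, applied to $G^\natural$ over $\ovl{k}$, they are conjugate under $U_{\lambda^\natural}(\ovl{k})$. By \eqref{eq:levitate} this says that $R_{k/F}(Z)$ has a $\ovl{k}$-point. As $F$ was arbitrary, Proposition~\ref{prop:empty} gives $Z(k)\neq\emptyset$.

In general we now know that $Z(\ks)\neq\emptyset$. The cocharacter $\lambda$ fixes $y$, so it takes values in the smooth group $H:=(G_y)^{\sm}$. The set $Z(\ks)$ is a Galois-equivariant torsor under $(H\cap U_\lambda)(\ks)$. But $H\cap U_\lambda$ is the group $U_\lambda$ formed in $H$, so it is split unipotent and its first Galois cohomology set is trivial. Hence $Z(k)\neq\emptyset$.
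\end{proof}

The subfield in Proposition~\ref{prop:empty} is not canonical. To obtain canonical constructions we work over one field that lies below all such subfields. Let $k_0$ be the largest perfect subfield of $\ks$. Thus $k_0=\ks$ in characteristic $0$, and $k_0=\bigcap_n(\ks)^{p^n}$ in characteristic $p$. The field $k_0$ is infinite and is stable under $\Gal(\ks/k)$. The degree $[\ks:k_0]$ is usually infinite.

\begin{defn}\label{defn:weilpoly}
A \emph{Weil polynomial} of degree at most $d$ is a function $f\colon V(\ks)\to k_0$ of the form
$$f(v)=\beta_0+\beta_1(v)+\beta_2(v,v)+\dots+\beta_d(v,\dots,v),$$
where $\beta_i$ is a $k_0$-multilinear form in $i$ variables. For $S\subseteq V(\ks)$, let $I(S)$ be the set of Weil polynomials that vanish on $S$. The \emph{Weil closure} $\cl(S)$ is the common zero set of $I(S)$.
\end{defn}

The composite of a Weil polynomial with a polynomial map of $\ks$-vector spaces is again a Weil polynomial. So the functions obtained on $X(\ks)$ do not depend on the embedding of $X$ in $V$.

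Suppose $x\in V(\ks)$, $\lambda\in Y_{\ks}(G)$ and $x_\lambda$ exists. Expanding by multilinearity shows that
\begin{equation}\label{eq:curve}
a\mapsto f(\lambda(a)\cdot x)\quad(a\in k_0^\times)\quad\text{is a polynomial in $a$ with constant term $f(x_\lambda)$.}
\end{equation}
If $S$ is $G(\ks)$-stable then so is $\cl(S)$. In that case \eqref{eq:curve} shows that $\cl(S)$ contains every point that is accessible over $\ks$ from one of its points.

\begin{prop}\label{prop:separation}
Suppose $k=\ks$. Let $y$ be accessible from $x$, and suppose $y\notin G(k)\cdot x$. Then $x\notin\cl(G(k)\cdot y)$.
\end{prop}

\begin{proof}
The transporter $\{g\in G\mid g\cdot x=y\}$ has no $k$-point. By Proposition~\ref{prop:empty} we can choose $F$ such that its Weil restriction is empty. Then $y$ does not lie in the geometric orbit $O:=G^\natural(\ovl{k})\cdot x\subseteq V^\natural(\ovl{k})$.

On the other hand, the Zariski closure $\ovl{O}$ is stable under $G(k)=G^\natural(F)$ and under taking limits along the cocharacters $\lambda^\natural$. So $y\in\ovl{O}$. The boundary $\ovl{O}\setminus O$ is closed and $G^\natural(\ovl{k})$-stable. It contains $G(k)\cdot y$ and it does not contain $x$. Hence there is a polynomial $h$ on $V^\natural(\ovl{k})$ that vanishes on $G(k)\cdot y$ and has $h(x)\neq0$.

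The restriction of $h$ to $V(k)=V^\natural(F)$ is a sum of diagonals of $F$-multilinear maps with values in $\ovl{k}$. Since $k_0\subseteq F$, these maps are $k_0$-multilinear. Choose a $k_0$-linear map $\phi\colon\ovl{k}\to k_0$ with $\phi(h(x))\neq0$. Then $\phi\circ h$ belongs to $I(G(k)\cdot y)$ and does not vanish at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}(ii)]
Only antisymmetry needs proof. Let $x_0,x_1,\dots,x_n=x_0$ be points of $V(k)$, each $1$-accessible from its predecessor. For each $i$, the point $x_i$ is accessible from $x_{i+1}$, so $x_i\in\cl(G(\ks)\cdot x_{i+1})$. By Proposition~\ref{prop:separation}, $x_i$ and $x_{i+1}$ are $G(\ks)$-conjugate. By part (i) they are $G(k)$-conjugate.
\end{proof}

\begin{rem}
In \cite{BHMR} the points need not be rational. If $\ell/k$ is finite, we may regard $V\otimes_k\ell$ as a $G$-module over $k$. This changes neither $G(k)$-orbits nor limits along elements of $Y_k(G)$. So Theorem~\ref{thm:order}(ii) holds for the $G(k)$-orbits in $X(\ovl{k})$. The same goes for part (i), with $G(k)$ in place of $G(\ks)$.
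\end{rem}

Here is the simplest situation in which the Zariski topology cannot see a degeneration.

\begin{example}\label{ex:frobenius}
Let $k=\ks$ be imperfect of characteristic $p$, and let $b\in k\setminus k^p$. Let $G=\SL_2$ act on $2\times2$ matrices by $g\cdot v=\Fr(g)\,v\,\Fr(g)^{-1}$, where $\Fr$ raises entries to the $p$th power. Put
$$x=\begin{pmatrix}1&b\\0&0\end{pmatrix},\qquad y=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\lambda(a)=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}.$$
Then $x_\lambda=y$. Both points lie in the closed geometric orbit of idempotents of rank one. Every matrix in $G(k)\cdot y$ has entries in $k^p$, so $x$ is not cocharacter-closed over $k$. It is cocharacter-closed over $\ovl{k}$, since its geometric orbit is closed.

To separate $x$ from $G(k)\cdot y$, choose a $k_0$-linear map $\phi\colon k\to k_0$ with $\phi(k^p)=0$ and $\phi(b)=1$. The Weil polynomial $f(v)=\phi(v_{12})$ vanishes on $G(k)\cdot y$, and $f(\lambda(a)\cdot x)=a^{2p}$.
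\end{example}

\section{Optimal cocharacters}
\label{sec:optimal}

In this section $G^\circ$ is pseudo-reductive, except in Example~\ref{ex:affine}. We first carry out the optimisation of Kempf, Rousseau and Hesselink with Weil polynomials in place of regular functions. Their finiteness arguments are not available, since the relevant modules have infinite dimension. We use Dickson's lemma and the completeness of the building instead. We then choose a canonical target set and descend from $\ks$ to $k$.

\subsection{The order of contact}\label{sec:contact}

Fix $x\in V(k)$ and a $G(\ks)$-stable subset $S$ of $V(\ks)$ such that $x\notin\cl(S)$. If $\lambda\in Y_{\ks}(G)$ and $x_\lambda$ exists, define
$$m_S(x,\lambda):=\min_{f\in I(S)}\ \ord_{a=0}f(\lambda(a)\cdot x).$$
This is a non-negative integer, since some $f\in I(S)$ is non-zero at $x$. By \eqref{eq:curve},
\begin{equation}\label{eq:positive}
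m_S(x,\lambda)>0\quad\text{if and only if}\quad x_\lambda\in\cl(S).
\end{equation}
Clearly $m_S(g\cdot x,g\lambda g^{-1})=m_S(x,\lambda)$ for $g\in G(\ks)$.

\begin{prop}\label{prop:concave}
There is a function $m\colon D_x\to\R_{\geq0}$, with $m([\lambda])=m_S(x,\lambda)$ whenever $\lambda\in Y_k(G)$ and $x_\lambda$ exists, that has the following properties.
\begin{itemize}
\item[(i)] For each maximal split torus $T$ there is a finite non-empty set $\Xi$ of characters, each a sum of elements of $\supp_T(x)$, such that
$$m(\zeta)=\min_{\chi\in\Xi}\langle\zeta,\chi\rangle\qquad\text{for all }\zeta\in D_x\cap\A_T.$$
\item[(ii)] For each $c>0$, the set $K_c:=\{\zeta\in D_x\mid m(\zeta)\geq c\}$ is closed and convex in $\V_k$.
\end{itemize}
\end{prop}

\noindent In (i), repetitions and the empty sum are allowed.

\begin{proof}
For $d\geq0$ put $E_d:=\bigoplus_{i=0}^dV(\ks)^{\otimes i}$, where the tensor powers are taken over $k_0$. The group $G(\ks)$ acts $k_0$-linearly on $E_d$, and the map
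$$\Phi_d\colon V(\ks)\to E_d,\qquad v\mapsto(1,v,v\otimes v,\dots,v^{\otimes d})$$
is equivariant. The Weil polynomials of degree at most $d$ are the composites of $\Phi_d$ with linear forms on $E_d$. Let $N_d$ be the $k_0$-span of $\Phi_d(S)$. Put $W_d:=E_d/N_d$, and let $w_d\in W_d$ be the image of $\Phi_d(x)$. Since $x\notin\cl(S)$, we have $w_d\neq0$ for large $d$.

By (V3), a point $\zeta\in\V_k$ determines a filtration of $V(\ks)$. This induces the tensor product filtration on $E_d$ and the quotient filtration on $W_d$. Let $m_d(\zeta)\in\R\cup\{\infty\}$ be the supremum of those $r$ for which $w_d$ lies in step $r$ of the filtration of $W_d$. Define $m:=\inf_dm_d$ on $D_x$.

Let $T$ be a maximal split torus. The weight decomposition of $V$ grades $E_d$ by finitely many characters of $T$. For $\mu\in Y(T)$ and $a\in k_0^\times$, the element $\mu(a)$ acts in degree $\chi$ as the scalar $a^{\langle\mu,\chi\rangle}\in k_0$. These elements preserve $N_d$, and $k_0$ is infinite, so $N_d$ is a graded subspace. Thus $W_d$ is graded. Write $w_d=\sum_\chi w_{d,\chi}$ and put $\Xi_d:=\{\chi\mid w_{d,\chi}\neq0\}$. Then
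\begin{equation}\label{eq:md}
m_d(\zeta)=\min_{\chi\in\Xi_d}\langle\zeta,\chi\rangle\qquad\text{for }\zeta\in\A_T.
\end{equation}
If $\lambda\in Y(T)$ and $a\in k_0^\times$, then $\Phi_d(\lambda(a)\cdot x)$ has image $\sum_\chi a^{\langle\lambda,\chi\rangle}w_{d,\chi}$ in $W_d$. The elements of $I(S)$ of degree at most $d$ are the functions induced by linear forms on $W_d$. It follows that $m([\lambda])=m_S(x,\lambda)$ when $x_\lambda$ exists.

Each element of $\Xi_d$ is a sum of at most $d$ elements of $\supp_T(x)$. Consider the tuples of non-negative integers $(n_\psi)_{\psi\in\supp_T(x)}$ with $\sum n_\psi\psi\in\bigcup_d\Xi_d$. By Dickson's lemma, finitely many of them are minimal for the componentwise order. Let $\Xi$ be the set of characters that these give. The elements of $\supp_T(x)$ are non-negative on $D_x\cap\A_T$, so (i) follows from \eqref{eq:md}. In particular $m$ is finite and non-negative.

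Suppose $w_d\neq0$. By \eqref{eq:md}, $m_d$ is concave and Lipschitz on each apartment. The Lipschitz constant is at most $d$ times the largest length of a weight of $V$, and this bound does not depend on the apartment. By (V1) and (V2), $m_d$ is concave and Lipschitz on $\V_k$. The same argument, applied to the function $\zeta\mapsto\sup\{r\mid x\in V_{\zeta\geq r}\}$, shows that $D_x$ is closed and convex. Since $K_c=D_x\cap\bigcap_d\{m_d\geq c\}$, we obtain (ii).
\end{proof}

A non-zero cocharacter is \emph{indivisible} if it is not of the form $n\mu$ with $n\geq2$.

\begin{prop}\label{prop:optimal}
Suppose $k=\ks$, and suppose some limit of $x$ lies in $\cl(S)$. Then $m_S(x,\lambda)/\|\lambda\|$ attains a positive maximum on the set of non-zero $\lambda\in Y_k(G)$ for which $x_\lambda$ exists. The indivisible cocharacters at which it does so form a single $U_\lambda(k)$-conjugacy class $\Omega(x,S)$. For $\lambda\in\Omega(x,S)$ we have $x_\lambda\in\cl(S)$ and $G_x(k)\subseteq P_\lambda(k)$.
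\end{prop}

\begin{proof}
By \eqref{eq:positive} the set $K_1$ is non-empty. It is closed and convex, and it does not contain the origin. Let $\zeta$ be its unique point nearest to the origin. If $\eta\in D_x$ and $m(\eta)>0$ then $\eta/m(\eta)\in K_1$. Hence $m(\eta)/\|\eta\|\leq1/\|\zeta\|$, with equality exactly when $\eta$ is a positive multiple of $\zeta$.

Choose an apartment $\A_T$ containing $\zeta$. By Proposition~\ref{prop:concave}(i), $K_1\cap\A_T$ is a rational polyhedron. The point $\zeta$ is the orthogonal projection of the origin onto the affine span of one of its faces, so $\zeta$ is rational. Let $\lambda\in Y(T)$ be the indivisible positive multiple of $\zeta$. The indivisible maximisers are then the cocharacters of class $[\lambda]$, which form one $U_\lambda(k)$-class by (V4).

We have $x_\lambda\in\cl(S)$ by \eqref{eq:positive}. The group $G_x(k)$ preserves $m_S(x,\cdot)$ and the norm. So it fixes $[\lambda]$, and it lies in $P_\lambda(k)$ by (V4).
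\end{proof}

\subsection{Cocharacter-closed limits}\label{sec:closed}

We need the rational Hilbert--Mumford Theorem for pseudo-reductive groups. For reductive groups the results of this subsection are in \cite{BHMR}. We derive them from Proposition~\ref{prop:optimal}.

\begin{lem}\label{lem:torus}
Suppose $k=\ks$. Suppose $x$ is not cocharacter-closed, and let $T_0$ be a torus of $G$ that fixes $x$. Then there is $\mu\in Y_k(G)$ centralising $T_0$ such that $x_\mu$ exists and $x_\mu\notin G(k)\cdot x$.
\end{lem}

\begin{proof}
Let $y$ be a limit of $x$ outside $G(k)\cdot x$, and put $S:=G(k)\cdot y$. Then $x\notin\cl(S)$ by Proposition~\ref{prop:separation}. Take $\mu\in\Omega(x,S)$. As $T_0(k)$ is dense in $T_0$, Proposition~\ref{prop:optimal} gives $T_0\subseteq P_\mu$. By (V4) we may choose $\mu$ inside a maximal torus of $P_\mu$ that contains $T_0$. Finally, $x_\mu$ lies in $\cl(S)$, which is $G(k)$-stable and does not contain $x$.
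\end{proof}

\begin{lem}\label{lem:exists}
Suppose $k=\ks$. Then every $x\in V(k)$ has a cocharacter-closed limit.
\end{lem}

\begin{proof}
Among the limits of $x$ choose one, $y=x_\lambda$, for which the maximal tori of $(G_y)^{\sm}$ have the largest possible dimension. Let $T_0$ be such a torus containing the image of $\lambda$. Suppose $y$ is not cocharacter-closed, and apply Lemma~\ref{lem:torus} to $y$ and $T_0$ to obtain $\mu$. By \eqref{eq:compose}, $y_\mu$ is a limit of $x$. It is fixed by the torus $T_0\,\mu(\Gm)$. This torus is larger than $T_0$, because $\mu$ does not fix $y$. We have contradicted the choice of $y$.
\end{proof}

\begin{lem}\label{lem:unique}
Let $k$ be arbitrary. Suppose a cocharacter-closed orbit $O$ is $1$-accessible from $x$. Then $O$ is $1$-accessible from every point accessible from $x$. In particular, $O$ is the only cocharacter-closed orbit accessible from $x$.
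\end{lem}

\begin{proof}
By induction it is enough to show that $O$ is $1$-accessible from each limit $x_\lambda$. Choose $\mu$ with $x_\mu\in O$. By (V1) and (V4), we may replace $\lambda$ by a $U_\lambda(k)$-conjugate and $\mu$ by a $U_\mu(k)$-conjugate so that both lie in one split torus. By \eqref{eq:ulimit} this does not change the orbits of $x_\lambda$ and $x_\mu$. Now \eqref{eq:commute} gives $(x_\lambda)_\mu=(x_\mu)_\lambda$, and this point lies in $O$ because $O$ is cocharacter-closed.
\end{proof}

Let $x\in V(\ks)$ be a point that is not cocharacter-closed over $\ks$. By Lemmas~\ref{lem:exists} and \ref{lem:unique}, there is a unique cocharacter-closed $G(\ks)$-orbit $S(x)$ accessible from $x$, and it contains a limit of $x$. Proposition~\ref{prop:separation} shows that $x\notin\cl(S(x))$. We may therefore define
$$\Omega_{\ks}(x):=\Omega(x,S(x)).$$
The orbit $S(x)$ is accessible from every limit $x_\lambda$. So Proposition~\ref{prop:separation} also shows that $x_\lambda\in\cl(S(x))$ only if $x_\lambda\in S(x)$. Hence
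\begin{equation}\label{eq:lands}
x_\lambda\in S(x)\qquad\text{for all }\lambda\in\Omega_{\ks}(x).
\end{equation}

If $k$ is perfect then $k_0=\ovl{k}$ and $G^\circ$ is reductive. Weil polynomials are then ordinary polynomials, and $S(x)$ is the closed orbit in the closure of the orbit of $x$. So in that case we have recovered Kempf's optimal class.

\subsection{Field extensions}\label{sec:fields}

The next proposition contains the case $\ell=\ks$ of Theorem~\ref{thm:separable}.

\begin{prop}\label{prop:galois}
Let $x\in V(k)$. Then $x$ is cocharacter-closed over $k$ if and only if it is cocharacter-closed over $\ks$. If it is not, then $\Omega_{\ks}(x)$ meets $Y_k(G)$.
\end{prop}

\begin{proof}
If $x$ is cocharacter-closed over $\ks$, then it is so over $k$ by Theorem~\ref{thm:order}(i). Suppose that $x$ is not cocharacter-closed over $\ks$, and put $S:=S(x)$.

Let $\gamma\in\Gal(\ks/k)$. Then $\gamma$ fixes $x$, so it stabilises $S$ by uniqueness. It also stabilises $k_0$, so $f\mapsto\gamma\circ f\circ\gamma^{-1}$ permutes $I(S)$. Therefore $m_S(x,\gamma\cdot\lambda)=m_S(x,\lambda)$ whenever $x_\lambda$ exists. The norm is also invariant, so $\Omega_{\ks}(x)$ is Galois-stable.

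We now descend as in \cite{Ke}. The group $P_\lambda$ is the same for all $\lambda\in\Omega_{\ks}(x)$, so it descends to a smooth $k$-subgroup $P$ of $G$. By Grothendieck's theorem, $P$ has a $k$-torus $T$ that is maximal over $\ks$. By (V4), exactly one element $\lambda$ of $\Omega_{\ks}(x)$ lies in $Y(T_{\ks})$. It is fixed by the Galois group, so $\lambda\in Y_k(G)$. By \eqref{eq:lands} we have $x_\lambda\notin G(\ks)\cdot x$. Hence $x$ is not cocharacter-closed over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
By Proposition~\ref{prop:galois}, $x$ is not cocharacter-closed over $\ks$, and the set
$$\Omega_k(x):=\Omega_{\ks}(x)\cap Y_k(G)$$
is non-empty. Let $\lambda$ belong to it. By \eqref{eq:lands} and Proposition~\ref{prop:galois}, $x_\lambda$ is cocharacter-closed over $k$. So (i) follows from Lemma~\ref{lem:unique}.

The group $U_\lambda(\ks)$ acts transitively on $\Omega_{\ks}(x)$. The action is free, since $U_\lambda\cap L_\lambda=1$. Taking Galois fixed points gives (ii).

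For $g\in G(k)$ we have $S(g\cdot x)=S(x)$. So (iii) follows from the equivariance of $m_S$ and from Proposition~\ref{prop:optimal}. Finally, if $\ell/k$ is separable algebraic then $\ks$ is a separable closure of $\ell$. So (iv) follows from Proposition~\ref{prop:galois} and the definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separable}]
By Proposition~\ref{prop:galois} we may assume that $k$ and $\ell$ are both separably closed. We use the following fact: a $k$-scheme of finite type that has an $\ell$-point has a $k$-point. Indeed, the reduced closure of the image of the $\ell$-point has a separable function field, so it is generically smooth.

Applying this fact to transporters shows that if $x$ is not cocharacter-closed over $k$, then it is not so over $\ell$.

Conversely, assume for a contradiction that $x$ is cocharacter-closed over $k$ but not over $\ell$. Let $T_0$ be a maximal torus of $(G_x)^{\sm}$, and let $L$ be its centraliser in $G$, a smooth group. By Lemma~\ref{lem:torus} there is $\mu\in Y_\ell(L)$ such that $x_\mu$ exists and $x_\mu\neq x$. By conjugacy of maximal tori, $\mu=g\lambda g^{-1}$ with $\lambda\in Y_k(L)$ and $g\in L(\ell)$. The conditions $g^{-1}\cdot x\in V_{\lambda\geq0}$ and $g^{-1}\cdot x\notin V_{\lambda=0}$ define a locally closed $k$-subscheme of $L$. So by the fact above we may take $g\in L(k)$, and thus $\mu\in Y_k(L)$.

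By Theorem~\ref{thm:order}(i) and \eqref{eq:ulimit}, some $U_\mu(k)$-conjugate $\mu'$ of $\mu$ fixes $x$. The smooth group $H:=(G_x\cap P_\mu)^{\sm}$ contains the image of $\mu'$, and it has $T_0$ as a maximal torus. After conjugating $\mu'$ by an element of $H(k)$ we may assume that $\mu'\in Y(T_0)$. Then $\mu$ and $\mu'$ lie in a common torus and $[\mu]=[\mu']$. So $\mu=\mu'$ by (V1). Hence $\mu$ fixes $x$, which is a contradiction.
\end{proof}

Theorem~\ref{thm:separable} is false for general smooth groups, even in characteristic $0$.

\begin{example}\label{ex:affine}
Let $G$ be the group of transformations $g(z)=\alpha z+\beta$ of the affine line. It acts on polynomials of degree at most $2$ by $g\cdot f=\alpha\,(f\circ g^{-1})$. Every cocharacter is a multiple of one of the form $\lambda_b(a)\colon z\mapsto b+a^{-1}(z-b)$. If $f$ is monic and quadratic, then
$$\lambda_b(a)\cdot f=a^{-1}f(b)+f'(b)(z-b)+a(z-b)^2.$$
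So $f$ has a limit along a non-zero cocharacter only if it has a root $b$, and then the limit along $\lambda_b$ has degree less than $2$. An irreducible separable monic quadratic is therefore cocharacter-closed over $k$ but not over $\ks$.
\end{example}

\section{Centres}
\label{sec:centres}

In this section $G$ is pseudo-reductive. An automorphism of the building that stabilises $\Sigma_x$ need not come from $G$, and there is no reason for it to preserve the function $m$. We get around this by bounding $m$ from below on a set of points that is defined by the geometry of $D_x$ alone. The use of flat pieces of maximal dimension is familiar from the theory of convex subsets of buildings; see \cite{Se}, \cite{KL}, \cite{LR}.

\begin{proof}[Proof of Theorem~\ref{thm:centre}]
Write $D:=D_x$. Suppose first that $x$ is cocharacter-closed over $k$, and let $\zeta\in D\cap\A_T$. Choose $\lambda\in Y(T)$ with the same sign as $\zeta$ on all roots and on all weights of $V$. Then $x_\lambda$ exists, and $x=u\cdot x_\lambda$ for some $u\in U_\lambda(k)$ by Theorem~\ref{thm:order}(i). All elements of $\supp_T(x_\lambda)$ vanish on $\zeta$, so $u\cdot(-\zeta)\in D$. This point is opposite to $u\cdot\zeta=\zeta$. Hence $\Sigma_x$ is completely reducible.

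Now suppose that $x$ is not cocharacter-closed over $k$. We construct a point as in (ii). Such a point has no opposite in $\Sigma_x$, so this will also complete the proof of (i). Take $S=S(x)$, let $m$ be the function of Proposition~\ref{prop:concave} on $D\subseteq\V_k$, and let $\lambda\in\Omega_k(x)$. Then $m([\lambda])>0$. Let $n\geq1$ be the largest dimension of a cone $D\cap\A$, where $\A$ is an apartment. Call $\A$ \emph{full} if $D\cap\A$ has dimension $n$.

Let $\A$ be full and put $C:=D\cap\A$. We claim that $m$ is not identically zero on $C$. Choose $\eta$ in the relative interior of $C$, lying on no root hyperplane that does not contain $C$. On some neighbourhood $N$ of $\eta$ in $C$ the roots have constant sign. So $P_\eta(k)$ fixes $N$ pointwise, and $N$ lies in every apartment through $\eta$. Choose an apartment $\A'$ containing $\eta$ and $[\lambda]$. The cone $D\cap\A'$ contains $N$ and has dimension at most $n$, so $\eta$ lies in its relative interior. On this cone $m$ is concave and non-negative, and it is positive at $[\lambda]$. Hence $m(\eta)>0$, and the claim follows.

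Let $J$ be the set of all $\zeta$ with the following property: for some full apartment $\A$ through $\zeta$, the cone $C=D\cap\A$ contains the ball of radius $1$ about $\zeta$ in the linear span of $C$. Clearly $J$ is non-empty. We next show that $J\subseteq K_c$ for some $c>0$.

Let $\zeta\in J$, with $\A=\A_T$ and $C$ as above. Let $\Xi$ be as in Proposition~\ref{prop:concave}(i), and let $\chi\in\Xi$. By the claim, $\chi$ does not vanish on $C$. Now $\chi$ is a sum of elements of $\supp_T(x)$, all of which are non-negative on $C$. One of the summands, say $\psi$, does not vanish on $C$. Since $\psi$ is non-negative on the ball about $\zeta$, we get
$$\langle\zeta,\chi\rangle\ \geq\ \langle\zeta,\psi\rangle\ \geq\ \big\|\psi|_{\operatorname{span}C}\big\|\ >\ 0.$$
Here $\psi$ is a weight of $V$, and $C$ is cut out by a set of weights of $V$. As the maximal split tori are $G(k)$-conjugate, only finitely many numbers $\|\psi|_{\operatorname{span}C}\|$ can occur. Let $c$ be the least of them. Then $m\geq c$ on $J$.

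Let $\Gamma$ be the group of all automorphisms that stabilise $D$. It stabilises $J$, so the set
$$K:=\bigcap_{\gamma\in\Gamma}\gamma(K_c)$$
contains $J$. Thus $K$ is a non-empty closed convex $\Gamma$-stable subset of $D$, and it does not contain the origin. Its point $\zeta_0$ nearest to the origin is non-zero and is fixed by $\Gamma$.

Finally let $\eta\in D$, and choose an apartment containing $\zeta_0$ and $\eta$. Each $\gamma\in\Gamma$ maps this apartment linearly onto an apartment. By Proposition~\ref{prop:concave}(i), for $t\geq0$ we have
$$m\big(\gamma(\zeta_0+t\eta)\big)\ \geq\ m(\gamma\zeta_0)+t\,m(\gamma\eta)\ \geq\ c.$$
So $\zeta_0+t\eta\in K$, and hence $\|\zeta_0+t\eta\|\geq\|\zeta_0\|$ for all $t\geq0$. It follows that the angle between $\zeta_0$ and $\eta$ is at most $\pi/2$. The point $\zeta_0/\|\zeta_0\|$ has the required properties.
\end{proof}

Following Serre \cite{Se}, a subgroup $H$ of $G$ is \emph{$G$-completely reducible over $k$} if, whenever $H\subseteq P_\lambda$ with $\lambda\in Y_k(G)$, there is $u\in U_\lambda(k)$ such that $H\subseteq uL_\lambda u^{-1}$. Let $\Sigma^H$ be the subcomplex of the spherical building formed by the points $\zeta$ with $H\subseteq P_\zeta$.

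\begin{cor}\label{cor:cr}
Let $H$ be a subgroup of $G$, not necessarily smooth.
\begin{itemize}
\item[(i)] If $H$ is not $G$-completely reducible over $k$, then $\Sigma^H$ has a point as in Theorem~\ref{thm:centre}(ii).
\item[(ii)] Let $\ell/k$ be separable. Then $H$ is $G$-completely reducible over $k$ if and only if $H_\ell$ is $G_\ell$-completely reducible over $\ell$.
\end{itemize}
\end{cor}

\begin{proof}
We use a generic tuple, as in \cite{BMRT}. Embed $G$ in some $\GL(W)$, and let $E$ be the smallest linear subspace of $\End(W)$ that contains the scheme $H$. The formation of $E$ commutes with field extensions. Let $x\in\End(W)^r$ be a basis of $E$, with $G$ acting by simultaneous conjugation.

The groups $P_\lambda$ and $L_\lambda$ are the intersections of $G$ with $\End(W)_{\lambda\geq0}$ and $\End(W)_{\lambda=0}$. So $H\subseteq P_\lambda$ if and only if $x_\lambda$ exists, and $H\subseteq L_\lambda$ if and only if $\lambda$ fixes $x$. Thus $\Sigma^H=\Sigma_x$. By Theorem~\ref{thm:order}(i) and \eqref{eq:ulimit}, $H$ is $G$-completely reducible over $k$ if and only if $x$ is cocharacter-closed over $k$. Now apply Theorems~\ref{thm:centre} and \ref{thm:separable}.
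\end{proof}

For reductive $G$, the existence of a centre of $\Sigma^H$ was already known from \cite{MT}, \cite{LR} and \cite{Ra}, and part (ii) for algebraic extensions was deduced from those results in \cite{BMR1}. The proof above does not use the classification of root systems.

In the geometric setting the dimension of the orbit bounds the length of any chain of degenerations. Our proof of Theorem~\ref{thm:order}(ii) gives no such bound, because the subfield $F$ varies from one step to the next.

\begin{question}
For fixed $G$ and $X$, is there a bound on the lengths of the chains of $G(k)$-orbits in the accessibility order?
\end{question}

\end{document}
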